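\documentclass{amsart}
\usepackage{amssymb, amsmath}

\title[Small canonical heights on $\PP^2$]{Small canonical heights of marked points and curves for endomorphisms of $\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hx}{{\hat{x}}}
\newcommand{\hy}{{\hat{y}}}
\newcommand{\hz}{{\hat{z}}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{abstract}
Given a one-parameter family of endomorphisms of $\PP^2$ over $\Qbar$ which preserves no web, and a marked point with Zariski dense orbit, we show that the canonical height of the point stays away from zero at all but finitely many parameters. This proves the relative dynamical Manin--Mumford and Bogomolov conjectures for marked points in such families. For a single map preserving no web, we bound the canonical height of a non-preperiodic curve from below, independently of its degree. Both results come from a rigidity theorem for the equilibrium measure.
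\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider a morphism $f:\PP^N\to\PP^N$ of degree $d\geq 2$ with algebraic coefficients. The canonical height $\hat{h}_f$ of Call and Silverman~\cite{cs} vanishes exactly at the preperiodic points, and Zhang~\cite{zhang} extended it to subvarieties. For a divisor $D$, Ingram~\cite{ingram} bounded the difference between $\hat{h}_f(D)$ and the naive height explicitly. He deduced an algorithm for computing $\hat{h}_f(D)$, and an asymptotic formula for its variation in families.

Such comparisons say nothing once the canonical height is smaller than the error term, and this is the range with which the conjectures of Manin--Mumford and Bogomolov type are concerned. We treat that range for $N=2$, under a single hypothesis on $f$.

A \emph{web} on $\PP^2$ assigns to the general point a finite non-empty set of tangent directions, varying algebraically. Foliations and pencils of curves are examples. We say that $f$ \emph{preserves} the web if $Df$ carries the directions at a general point onto those at its image. The maps with this property have been classified by Favre and Pereira~\cite{fp1, fp2}, and they include skew products, symmetric products and Latt\`{e}s maps. In each degree they all lie in a proper Zariski closed set (Proposition~\ref{prop:general}).

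\subsection{The canonical height of a marked point}
Let $B$ be a smooth irreducible quasi-projective curve, let $(f_t)_{t\in B}$ be an algebraic family of endomorphisms of $\PP^2$ of degree $d\geq 2$, and let $P:B\to\PP^2$ be a morphism, all defined over $\Qbar$. We also regard $f$ and $P$ as a map and a point over an algebraic closure of $\Qbar(B)$. If $\hat{h}_f(P)>0$, the specialization theorem of~\cite{cs} shows that the parameters at which $P_t$ is preperiodic have bounded height. Our main result is that they are finite in number, unless the orbit of $P$ lies on a curve.

\begin{theorem}\label{th:rel}
Suppose that the generic fibre $f$ preserves no web, and that the orbit of $P$ is Zariski dense in $\PP^2$. Then there is an $\epsilon>0$ such that
\[\left\{t\in B(\Qbar):\hat{h}_{f_t}(P_t)<\epsilon\right\}\]
is finite. In particular, $P_t$ is preperiodic for $f_t$ for only finitely many $t$.
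\end{theorem}

The last assertion is a case of the relative dynamical Manin--Mumford conjecture of DeMarco and Mavraki~\cite{dm}, and the first is its Bogomolov form. The model is the theorem of Masser and Zannier~\cite{mz} on torsion values of a section in a family of simple abelian surfaces, since extended to all abelian schemes by Gao and Habegger~\cite{gh}. A Bogomolov form for products of elliptic families is due to K\"{u}hne~\cite{kuhne}. In dynamics, work on the problem has centred on products of maps of one variable; see, for example, \cite{bdem, fg, dao, ms}. Theorem~\ref{th:rel} needs no group law or product structure, and no assumption on how the family degenerates.

\subsection{The canonical height of a curve}
We normalize the height of a divisor as in~\cite{ingram}. Thus $\hat{h}_f(D)$ is linear in $D$, and on $\PP^2$ we have $\hat{h}_f(f_*D)=d^2\hat{h}_f(D)$ and $\hat{h}_f(f^*D)=\hat{h}_f(D)$.

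\begin{theorem}\label{th:gap}
Let $f$ be an endomorphism of $\PP^2$ of degree $d\geq 2$ over $\Qbar$ which preserves no web. Then $f$ has only finitely many periodic curves, and there is a constant $c=c(f)>0$ such that
\[\hat{h}_f(D)\geq c\]
for every irreducible curve $D$ over $\Qbar$, of any degree, which is not preperiodic.
\end{theorem}

The bound cannot grow with the degree, as one sees by pulling back lines. By Zhang's inequality on successive minima~\cite{zhang}, all but finitely many algebraic points of such a curve have canonical height at least $c/(3\deg D)$. This is the dynamical Bogomolov conjecture for $f$, with the dependence on the degree that Amoroso and David~\cite{ad} conjectured for tori. It also follows that preperiodicity of a curve under such a map is decidable: one computes its forward images while running the algorithm of~\cite{ingram}, and stops on finding a repetition or a positive lower bound for the height.

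Dynamical Manin--Mumford was proved for split maps by Ghioca, Nguyen and Ye~\cite{gny}, with a uniform version by Ji and Yap~\cite{jy}, and for regular polynomial maps of the plane, under a condition at infinity, by Dujardin, Favre and Ruggiero~\cite{dfr}. Closest to Theorem~\ref{th:gap} is the work of Gauthier and Taflin~\cite{gt}, building on the proof of the critical height conjecture of~\cite{ingram} in~\cite{gtv}. They show that the endomorphisms of $\PP^2$ with a special curve of bounded degree are not Zariski dense.

Our constants $\epsilon$ and $c$ are not effective, and we do not treat maps which preserve a web. Theorem~\ref{th:gap} fails for a map preserving a pencil of lines, since members of the pencil have arbitrarily small positive height.

\subsection{The equilibrium measure}
Now let $f$ be defined over $\CC$, with Green current $T$ and equilibrium measure $\mu=T\wedge T$. We say that $\mu$ is \emph{woven} if there are a continuous function $\chi\geq 0$ of compact support on the unit disc $\DD$, and a positive measure $\theta$ on the space of holomorphic maps $\kappa:\DD\to\PP^2$, such that
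\begin{equation}\label{eq:woven}
\mu=\int\kappa_*(\chi\cdot\kappa^*T)\,d\theta(\kappa).
\end{equation}

\begin{theorem}\label{th:rigid}
If the equilibrium measure of an endomorphism of $\PP^2(\CC)$ of degree $d\geq 2$ is woven, then the endomorphism preserves a web.
\end{theorem}

We prove this in Section~\ref{sec:local}, and show in Section~\ref{sec:global} that a failure of either arithmetic theorem produces~\eqref{eq:woven}. The principle that curves of small genus have limits made of discs is due to Bedford, Lyubich and Smillie, Dujardin, and Dinh (see~\cite{dinh, duj}), and Ji and Xie~\cite{jx} recently applied it to small curves in families. The central step of Theorem~\ref{th:rigid} compares two backward orbits of one point, and finds that a transverse measure is invariant under translations. It is a simple relative of the drift arguments of Benoist and Quint~\cite{bq} and of Brown and Rodriguez Hertz~\cite{brh}.

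\section{Local contributions: rigidity at a complex place}\label{sec:local}

In this section $f$ is an endomorphism of $\PP^2(\CC)$ of degree $d\geq 2$, $\omega$ is the Fubini--Study form, and $J=\supp\mu$. We refer to~\cite{ds} for the following facts. The current $T=\lim d^{-n}f^{n*}\omega$ has continuous potentials, which are uniform limits of those of $d^{-n}f^{n*}\omega$, and $f^*T=dT$. The measure $\mu$ is mixing and gives no mass to complex analytic curves. The functions $\log\|Df^{\pm1}\|$ are $\mu$-integrable, and the Lyapunov exponents satisfy $\lambda_1\geq\lambda_2>0$. We write $B_\rho$ for the ball of radius $\rho$ about $0\in\CC^2$.

A \emph{regular web} on an open set consists locally of finitely many pairwise transverse non-singular holomorphic foliations. A \emph{projective structure} is an atlas of holomorphic charts with transition maps in $\operatorname{PGL}_3(\CC)$. We say that $f$ has a \emph{local structure} if almost every $x$ carries a germ $s_x$ of a regular web, or almost every $x$ carries a germ $s_x$ of a projective structure, such that for almost every $x$:
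\begin{enumerate}
\item $f_*s_x=s_{f(x)}$;
\item for almost every $y$ near $x$, the germ $s_y$ is the germ of $s_x$ at $y$.
\end{enumerate}
The next statement is proved in Appendix~\ref{ap:webs}.

\begin{proposition}\label{prop:alg}
If $f$ has a local structure, then $f$ preserves a web.
\end{proposition}

So our task is to construct a local structure from~\eqref{eq:woven}.

\subsection{Normal forms}
A \emph{history} is a two-sided orbit $\hx=(x_j)_{j\in\ZZ}$, and $\hx_n$ denotes its $n$-th forward shift. The measure $\mu$ lifts to a mixing measure $\hat\mu$ on histories. Given $x_0$, the past is obtained by choosing successive preimages uniformly at random. When we speak of almost every pair or triple of histories, they have the same $x_0$ and independent pasts.

We fix $\epsilon>0$, small in terms of $\lambda_1$ and $\lambda_2$, and cite the following result (see also~\cite[Section~3]{dupont}).

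\begin{lemma}[Berteloot--Dupont--Molino~\cite{bdm}]\label{lem:nf}
For almost every $\hx$ there is a holomorphic map $\phi_\hx:\CC^2\to\PP^2$ with discrete fibres and $\phi_\hx(0)=x_0$, and there are polynomial automorphisms $A_{\hx,n}=A_{\hx,1}\circ\cdots\circ A_{\hx_{n-1},1}$ of $\CC^2$, all measurable in $\hx$, such that
\begin{equation}\label{eq:nf}
f^n\circ\phi_\hx\circ A_{\hx,n}=\phi_{\hx_n}.
\end{equation}
For a measurable function $C\geq 1$ with $C(\hx_{\pm1})\leq e^\epsilon C(\hx)$, they have the following properties.
\begin{enumerate}
\item The map $\phi_\hx$ is $C(\hx)$-bi-Lipschitz on $B_{1/C(\hx)}$, and all inverse branches along $\hx$ are defined on the image of this ball.
\item If $\lambda_1=\lambda_2$, then $A_{\hx,n}$ is linear, with singular values between $e^{-n(\lambda_1+\epsilon)}$ and $e^{-n(\lambda_1-\epsilon)}$.
\item If $\lambda_1>\lambda_2$, then $A_{\hx,n}(z)=(a_nz_1+c_nz_2^q,\ b_nz_2)$, where
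\[\big|\log|a_n|+n\lambda_1\big|\leq n\epsilon,\quad \big|\log|b_n|+n\lambda_2\big|\leq n\epsilon,\quad |c_n|\leq C(\hx_n)e^{-n(\lambda_1-\epsilon)},\]
and $c_n=0$ unless $q=\lambda_1/\lambda_2$ is an integer.
\end{enumerate}
\end{lemma}

The charts in~\cite{bdm} are local, but~\eqref{eq:nf} extends them to $\CC^2$. Put $T_\hx=\phi_\hx^*T$ and $\mu_\hx=T_\hx\wedge T_\hx$, so that $A_{\hx,n}^*T_\hx=d^{-n}T_{\hx_n}$. A \emph{block} is a compact set of histories on which $C$ is bounded and $\hx\mapsto\phi_\hx$ is continuous. By Lusin's theorem, a set of full measure contains blocks of measure arbitrarily close to $1$, on which any further measurable data may be assumed continuous. Along a convergent sequence in a block, local potentials of $T_\hx$ converge uniformly.

If $y$ is near $x_0$, the inverse branches along $\hx$ define a history $\hy$ of $y$, which we call a \emph{neighbour} of $\hx$. All branches of a given order have the same weight, so $\hat\mu$ is locally the product of $\mu$ and a measure on pasts. Hence a property of almost all histories holds, for almost every $\hx$, at its neighbours over almost every nearby $y$. The same is true for pairs and triples. Moreover, $\phi_\hy=\phi_\hx\circ\psi$, where
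\begin{equation}\label{eq:trans}
\psi\text{ is affine if }\lambda_1=\lambda_2,\qquad \psi(z)=(\alpha z_1+p(z_2),\ \beta z_2+\gamma)\text{ if }\lambda_1>\lambda_2,
\end{equation}
with $p$ a polynomial. Indeed, $\psi=A_{\hx_{-n},n}^{-1}\circ\psi_n\circ A_{\hy_{-n},n}$, and the Taylor coefficients of order $k$ of $\psi_n=\phi_{\hx_{-n}}^{-1}\circ\phi_{\hy_{-n}}$ are at most $e^{O(kn\epsilon)}$. Letting $n\to\infty$, we find that $z_1^iz_2^j$ does not occur in the $l$-th component of $\psi$ when $i\lambda_1+j\lambda_2>\lambda_l$.

\subsection{The real-analytic hull of $J$}

\begin{lemma}\label{lem:hull}
For almost every $x$ there is a unique germ $M=M_x$ of real-analytic submanifold which contains $J$ near $x$, and on which any real-analytic function vanishing on a non-empty open subset of $J$ is zero. We have $f(M_x)=M_{f(x)}$. If $f$ has no local structure, then $M_x$ is open for almost every $x$, or is a totally real surface for almost every $x$.
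\end{lemma}

\begin{proof}
Let $k(x)$ be the least dimension of a real-analytic submanifold containing $J$ near $x$. This function is invariant away from the critical set, so it equals a constant $k$ almost everywhere. Let $M$ be such a connected submanifold of dimension $k$. Suppose that a non-zero analytic function on $M$ vanishes on an open piece of $J$. Its order of vanishing is minimal on a smaller open piece. There, one of its partial derivatives vanishes on $J$ and has non-zero differential. So $k(y)<k$ on a set of positive measure, which is absurd. Uniqueness and invariance follow.

As $\mu$ charges no complex curve, $k\geq 2$. If $k=2$, then $M$ is totally real at some point of $J$, and so at almost every point by ergodicity.

Let $k=3$. If $M$ is Levi-flat, it is locally $\{\Im h=0\}$ with $h$ a holomorphic submersion. The foliation by the levels of $h$ is canonical, and gives a local structure. Otherwise $M$ is Levi non-degenerate at almost every point. By Cartan's theory (see~\cite{cm}), near a point where its curvature is non-zero, $M$ carries a contact form which is invariant up to sign under biholomorphisms. Backward orbits are recurrent and contract all tangent vectors, so this happens only on a null set. The curvature therefore vanishes on $J$, and hence on $M$. Thus $M$ is locally biholomorphic to the unit sphere. Local automorphisms of the sphere are projective, so we obtain a canonical projective structure, which is a local structure.
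\end{proof}

\subsection{Equal exponents}
We use Ledrappier's invariance principle~\cite{led} (see also~\cite{av}). Let $S$ be an invertible measure-preserving map of a probability space, and let $\mathcal{B}$ be a sub-$\sigma$-algebra with $S^{-1}\mathcal{B}\subseteq\mathcal{B}$ whose iterates generate. Let $A$ be a $\mathcal{B}$-measurable matrix cocycle, with $\log\|A^{\pm1}\|$ integrable and all Lyapunov exponents equal. Then every invariant lift of the measure to the projective bundle has $\mathcal{B}$-measurable fibre measures.

\begin{proposition}\label{prop:equal}
If $\lambda_1=\lambda_2$, then $f$ has a local structure.
\end{proposition}

\begin{proof}
By averaging, $\hat\mu$ has a $Df$-invariant lift to the bundle of tangent directions. Taking for $\mathcal{B}$ the $\sigma$-algebra generated by $x_0$, we see that its fibre measures depend only on $x=x_0$. Call them $m_x$, so that $Df_*m_x=m_{f(x)}$. We claim that, for almost every $\hx$, the measure $m_y$ read in the chart $\phi_\hx$ is the same for almost all $y$ near $x_0$.

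Fix a block, and a small ball $U$ over which it has positive measure. Almost any choice of the radius gives $\sum_n\mu\{\operatorname{dist}(\cdot,\partial U)<e^{-n\epsilon}\}<\infty$. The neighbours over $U$ of this part of the block form a set $U\times W$, where $W$ is a set of infinite inverse branches. By~\eqref{eq:trans}, each $w\in W$ defines an affine structure on $U$, and we trivialize the tangent bundle over $U\times\{w\}$ by parallel transport to the centre.

Let $S$ be the first return map of the backward shift to $U\times W$, with return time $\tau$, and let $\mathcal{B}$ be generated by the functions $w\circ S^j$ and $\tau\circ S^j$ for $j\geq 0$. Its iterates generate, because inverse branches contract. The derivative cocycle is $\mathcal{B}$-measurable, because inverse branches are affine. It is log-integrable by Kac's formula, and its exponents are equal. So $m$ is $\mathcal{B}$-measurable in our trivialization. By the Borel--Cantelli lemma, $\operatorname{dist}(x_{-n},\partial U)\geq e^{-n\epsilon}$ for large $n$. Hence the atom of $\mathcal{B}$ through almost every point is a neighbourhood of that point in $U\times\{w\}$. This proves the claim on $U\times W$, and by ergodicity in general.

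If $m_x$ has atoms, those of largest mass form a finite invariant set of directions, constant in the charts. This is a local structure. Otherwise the conformal barycentre of $m_x$ is a Hermitian form up to scale, which is again invariant and constant in the charts. By Lemma~\ref{lem:hull}, two cases remain.

If $M$ is a totally real surface, this form induces a real-analytic conformal structure on $M$. It is determined by its values on $J$, and so is invariant. Its two isotropic directions extend holomorphically to a regular web.

If $M$ is open, the transition map between the charts of two histories of $x$ is conformal, for constant Hermitian metrics, at almost every point and hence everywhere. In dimension two the conformal factor of a holomorphic map is constant, since K\"{a}hler forms are closed, and so the map is affine. All the charts therefore define the same projective structure.
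\end{proof}

\subsection{Magnifying a woven measure}
From now on $\lambda_1>\lambda_2$. The $z_2$-axis of the chart $\phi_\hx$ is tangent to the slow Oseledets direction $E(x_0)$, which does not depend on the past. Put $\pi_\hx=z_2\circ\phi_\hx^{-1}$ near $x_0$. Its levels form the \emph{fast foliation} $\mathcal{F}_\hx$. By~\eqref{eq:trans}, neighbours have the same fast foliation, so $\mathcal{F}_\hx$ is transverse to $E$ almost everywhere near $x_0$.

Write $\gamma_{\hx,n}=\phi_\hx\circ A_{\hx,n}$. For a finite measure $\sigma$ on $\PP^2$, put $\sigma_{\hx,n}=d^{2n}\gamma_{\hx,n}^*\sigma$. Note that $\mu_{\hx,n}=\mu_{\hx_n}$.

\begin{lemma}\label{lem:density}
Let $\sigma^{(n)}$ be finite positive measures, and let $\rho>0$.
\begin{enumerate}
\item If their masses are bounded, then $\sigma^{(n)}_{\hx,n}(B_\rho)$ is bounded in $\hat\mu$-probability.
\item If they converge in norm to $h\mu+\sigma_s$, with $\sigma_s$ singular to $\mu$, then the variation of $\sigma^{(n)}_{\hx,n}-h(x_0)\mu_{\hx_n}$ on $B_\rho$ tends to $0$ in probability.
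\end{enumerate}
\end{lemma}

\begin{proof}
Fix a block $K$, and $r>0$ with $r<1/C$ on $K$. Choose $r'$ so small that $\phi_{\hy'}(B_{r'})\subseteq\phi_\hy(B_r)$ whenever $\hy,\hy'\in K$ and $\phi_{\hy'}(B_{r'})$ meets $\phi_\hy(B_{r'})$. Suppose that $\hx_n,\hx'_n\in K$, and that $\gamma_{\hx,n}(B_{r'})$ and $\gamma_{\hx',n}(B_{r'})$ share a point. Then the two inverse branches agree, so $x_0'$ lies in $\gamma_{\hx,n}(B_r)$, a set of measure at most $d^{-2n}$. By Fubini's theorem,
\[\int_{\hx_n\in K}\sigma_{\hx,n}(B_{r'})\,d\hat\mu(\hx)\leq\|\sigma\|.\]
For some $j$ depending on $\rho$ and $K$, we have $\gamma_{\hx,n}(B_\rho)\subseteq\gamma_{\hx,n-j}(B_{r'})$ whenever $\hx_n\in K$. Since $\hat\mu(K)$ may be close to $1$, this gives (1).

Claim (2) is clear for a constant sequence with $h$ continuous and $\sigma_s$ carried by a compact null set. The general case follows by approximation in norm, using (1).
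\end{proof}

Call a current $R$ on an open set $U\subseteq\PP^2$ \emph{admissible} if
\[R=\int[\Phi=0]\,d\theta(\Phi)\qquad\text{and}\qquad 0\neq R\wedge T\leq\mu,\]
where $\theta$ is a finite measure on a compact set of holomorphic submersions $\Phi:U\to\CC$. The curves $\Phi=0$ are the \emph{sheets} of $R$.

A woven measure yields an admissible current. To see this, take a pair $(\kappa_0,\zeta_0)$ which is typical for the finite measure $(\chi\kappa^*T)(d\zeta)\,d\theta(\kappa)$ in~\eqref{eq:woven}. Then $\chi(\zeta_0)>0$ and $\chi\kappa_0^*T\neq0$. Also $\kappa_0'(\zeta_0)\neq0$, since $\kappa_0^*T$ has no atoms. The discs close to $\kappa_0$ form a set of finite measure, and their pieces near $\zeta_0$ are graphs in a fixed bidisc. A small multiple of the integral of these graphs is admissible.

\begin{lemma}\label{lem:zoom}
Let $R$ be admissible, with $R\wedge T=h\mu$. Let $Y\subseteq\{h>0\}$ be a compact set and $K$ a block, both of positive measure. Let $\sigma^{(n)}$ converge in norm to a measure singular to $\mu$. Then, for a sequence of $n\to\infty$, there are histories $\hx=\hx(n)$ in a fixed block, with $x_0\in Y$ and $\hx_n\in K$, such that
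\[\hx_n\to\hy\in K,\qquad \sigma^{(n)}_{\hx,n}\to0,\qquad d^n\gamma_{\hx,n}^*R\to R_\infty\quad\text{on }\CC^2.\]
Here $R_\infty\wedge T_\hy=c\mu_\hy$ with $c>0$, and
\begin{equation}\label{eq:limit}
R_\infty=\int[z_2=a]\,d\nu(a)+\int[z_1=p(z_2)]\,d\theta_\infty(p),
\end{equation}
where $p$ runs over the polynomials of degree at most $\lambda_1/\lambda_2$.
\end{lemma}

\begin{proof}
We may assume that $h$ is bounded away from zero on $Y$. The measures $R\wedge d^{-n}f^{n*}\omega$ have bounded mass near $Y$, by the Chern--Levine--Nirenberg inequality. By the proof of Lemma~\ref{lem:density}(1), the mass of $d^n\gamma_{\hx,n}^*R$ on each ball is therefore bounded in probability. Apply Lemma~\ref{lem:density}(2) to $R\wedge T$ and to $\sigma^{(n)}$. By mixing, the event that $x_0\in Y$ and $\hx_n\in K$ has probability bounded below. A diagonal argument now gives everything but~\eqref{eq:limit}.

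The functions $\Phi\circ\phi_\hx$ are uniformly bounded near $0$, and their differentials at $0$ are bounded below. After composing with $A_{\hx,n}$, the monomials $z_1^iz_2^j$ with $i\lambda_1+j\lambda_2>\lambda_1$ contribute $O(e^{-n(\lambda_1+2\epsilon)})$ on compact sets. What remains has the form $\alpha z_1+p(z_2)$ with $\deg p\leq\lambda_1/\lambda_2$, and its linear part has size $\gg e^{-n(\lambda_1+\epsilon)}$. So after normalization, $\Phi\circ\gamma_{\hx,n}$ approaches the compact set of such polynomials of norm $1$, uniformly in $\Phi$. The sheets meeting $B_\rho$ have bounded total weight, since each has area bounded below in $B_{2\rho}$. Passing to a limit of the weights gives~\eqref{eq:limit}.
\end{proof}

\begin{proposition}\label{prop:gibbs}
Suppose that $\mu$ is woven and that $f$ has no local structure. Then for almost every $\hx$ there is a unique locally finite measure $\nu_\hx$ on $\CC$ with
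\begin{equation}\label{eq:gibbs}
\mu_\hx=\int T_\hx\wedge[z_2=a]\,d\nu_\hx(a).
\end{equation}
\end{proposition}

\begin{proof}
The restriction of $T_\hx$ to a line is never zero. Otherwise the restriction of $\phi_\hx$ would lift to a level set of the homogeneous Green function in $\CC^3$, and so be constant by Liouville's theorem. This gives uniqueness.

For existence, it suffices to find an admissible $R$ whose sheets are leaves of one holomorphic foliation, transverse to $E$ on a set of positive $R\wedge T$-measure. Indeed, apply Lemma~\ref{lem:zoom} with a set $Y$ on which the angle is bounded below. The term in $z_2$ then dominates the other non-constant terms of $\Phi\circ\gamma_{\hx,n}$, so $\theta_\infty=0$. Thus every block of positive measure contains a history satisfying~\eqref{eq:gibbs}, as required.

Start from any admissible current, and apply Lemma~\ref{lem:zoom}. We work in a small ball about $0$, which $\phi_\hy$ identifies with a neighbourhood of $y_0\in J$. By choosing $K$ suitably, we may assume that $\mathcal{F}_\hy$ is transverse to $E$ almost everywhere there. If the first term of~\eqref{eq:limit} has non-zero product with $T$ in this ball, we are done. If not, we obtain an admissible current
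\[R=\int[z_1=p(z_2)]\,d\theta(p),\]
with $\theta$ a finite measure on a compact set of polynomials of bounded degree.

For $\eta\geq0$, let $\sigma^\eta$ be the finite measure obtained by integrating, against $\theta\times\theta$, the counting measure of the points where two distinct sheets meet at an angle at most $\eta$. We claim that $\sigma^0$ is singular to $\mu$. Write $\theta$ as a countable sum of measures, each carried by a smooth irreducible algebraic family $\mathcal{P}$ of polynomials and charging no proper subvariety of it. Almost every pair $(p,\tilde p)$ is then general in a product of two such families. So if $p-\tilde p$ has a multiple root $a$, this root persists and moves holomorphically with $p$. Differentiating $p(a)=\tilde p(a)$ gives $\dot p(a)=0$ for every $\dot p$ tangent to $\mathcal{P}$ at $p$. The point of tangency is thus a critical value of the map $\mathcal{P}\times\CC\to\CC^2$, $(p,a)\mapsto(p(a),a)$. These critical values lie on a curve, and the claim follows.

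Apply Lemma~\ref{lem:zoom} again, to this $R$ and to $\sigma^{(n)}=\sigma^{1/n}$. Suppose that two polynomials in the support of $\theta_\infty$ have non-constant difference. Their graphs meet in some $B_\rho$. By Hurwitz's theorem, so do any two magnified sheets close to them, and such pairs have weight bounded below. These sheets have bounded slope after magnification. Before it, their slopes in the chart $\phi_\hx$ are $O((|a_n|+|c_n|)/|b_n|)$, which is exponentially small. This contradicts $\sigma^{(n)}_{\hx,n}\to0$.

So the graphs in the new limit~\eqref{eq:limit} are leaves of a single holomorphic foliation $\mathcal{G}$. As before, we may assume that the first term has zero product with $T$ near $0$, so that the second has product $c\mu$. If $\mathcal{G}$ is transverse to $E$ on a set of positive measure, we are done. Otherwise $E$ agrees almost everywhere with a holomorphic line field near some point of $J$. By ergodicity it does so near almost every point, and this is a local structure.
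\end{proof}

\subsection{Comparing two pasts}
We keep the hypotheses of Proposition~\ref{prop:gibbs}. By uniqueness, $\nu_\hx$ is measurable in $\hx$, and its pullback under multiplication by $b_n$ is $d^{-n}\nu_{\hx_n}$. The measures of neighbours correspond under~\eqref{eq:trans}. Let $\tau_\hx$ be the restriction of $T_\hx$ to the line $z_2=0$, a non-zero measure without atoms.

\begin{lemma}\label{lem:atoms}
For almost every pair of histories, $\mathcal{F}_\hx$ and $\mathcal{F}_{\hx'}$ are transverse at $x_0$. Consequently $E$ is the only measurable invariant line field on $(\PP^2,\mu)$.
\end{lemma}

\begin{proof}
Consider the law of the germ $\mathcal{F}_\hx$ given $x_0=x$, and let $a(x)$ be the largest mass of an atom. This law is the average of the images of the laws at the $d^2$ preimages of $x$. So $a\leq d^{-2}f_*a$. Integration shows that equality holds, and so $a$ is constant.

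Suppose that $a>0$. An atom of mass $a$ then pulls back to an atom of mass $a$ at every preimage. By ergodicity these atoms form an invariant set of constant finite size, and it contains $\mathcal{F}_\hx$ for almost every $\hx$. Each of them is the fast foliation of a positive measure of pasts defined on a common ball, and so is also an atom at nearby points. They form a local structure, contrary to hypothesis.

So the two germs are almost surely distinct. They are then transverse off a curve, and passing to neighbours gives the first claim. An invariant line field other than $E$ would be the fast direction of almost every history, which gives the second.
\end{proof}

\begin{proposition}\label{prop:drift}
Let $V_\hx\subseteq\CC$ be the group of translations preserving $\nu_\hx$. Either $V_\hx=\CC$ for almost every $\hx$, or $V_\hx$ is a real line for almost every $\hx$. In the second case there is a real plane $\Pi_\hx$ in the tangent space at $x_0$ such that, for almost every pair of histories,
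\[d\pi_\hx(\Pi_\hx)\subseteq V_\hx\qquad\text{and}\qquad d\pi_{\hx'}(\Pi_\hx)\subseteq V_{\hx'}.\]
\end{proposition}

\begin{proof}
Let $K$ be a block of measure close to $1$ on which $\nu_\hx$ is continuous, and take a typical pair $\hx,\hx'$. In both charts the $z_2$-axis is tangent to $E(x_0)$. So, by Lemma~\ref{lem:atoms}, the derivative of $\phi_{\hx'}^{-1}\circ\phi_\hx$ at $0$ is
\[L(z)=(\gamma z_1,\ \beta z_1+\alpha z_2),\qquad\alpha\beta\gamma\neq0.\]
We magnify both charts by the homotheties $H_r(z)=rz$, where $r=e^{-j}$.

Let $n$ and $m$ be the first times with $|a_n|\leq r$ and $|b_m|\leq r$, and define $n'$ and $m'$ likewise from $\hx'$. As functions of $j$, these four times are $O(j)$ and have fibres of bounded size. By the ergodic theorem, $\hx_n$, $\hx_m$, $\hx'_{n'}$ and $\hx'_{m'}$ all lie in $K$ for infinitely many $j$. Along a subsequence,
\[\hx_n\to\hy,\qquad\hx_m\to\hz,\qquad r/a_n\to u\neq0,\qquad r/b_m\to v\neq0,\]
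and similarly for $\hx'$.

By Lemma~\ref{lem:nf}(3), $A_{\hx,n}^{-1}\circ H_r$ converges to $z\mapsto(uz_1,0)$. So $d^nH_r^*T_\hx$ converges, with uniform convergence of potentials, to the current $\int[z_1=a]\,d\tau(a)$, where $\tau$ is the pullback of $\tau_\hy$ under multiplication by $u$. Likewise $d^mH_r^*\nu_\hx$ converges to the pullback $\nu$ of $\nu_\hz$ under multiplication by $v$. By~\eqref{eq:gibbs},
\[d^{n+m}H_r^*\mu_\hx\to\tau\times\nu.\]
The second chart gives $\tau'\times\nu'$ in the same way.

The two charts describe the same current $T$ and the same measure $\mu$, and all the limits are non-zero. Hence the pullback of $\tau'$ under $z_1\mapsto\gamma z_1$ is proportional to $\tau$, and $L^*(\tau'\times\nu')$ is proportional to $\tau\times\nu$. It follows that the pullback of $\nu'$ under $z_2\mapsto\beta z_1+\alpha z_2$ is a fixed multiple of $\nu$. This holds for $\tau$-almost every $z_1$, and so by continuity for every $z_1\in\supp\tau$. Therefore
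\begin{equation}\label{eq:drift}
\nu\text{ is invariant under translation by }(\beta/\alpha)(\supp\tau-\supp\tau).
\end{equation}

Since $\tau$ has no atoms, $V_\hz$ is not discrete. The set of histories with non-discrete $V$ is invariant. It cannot be null, or we could have chosen $K$ to avoid it, so it has full measure. A group of the form $\RR\times\ZZ$ cannot occur, since the spacing of its components would be multiplied by $|b_n|^{-1}$ under the shift, contradicting recurrence. This proves the dichotomy.

In the second case, \eqref{eq:drift} shows that $\supp\tau_\hy$ lies on a real affine line. By the same argument this holds for almost every history; let $W_\hx$ be the direction of that line. We have $V_\hx=b_mV_{\hx_m}$ and $W_\hx=a_nW_{\hx_n}$. Repeat the construction with $V$ and $W$ continuous on $K$. Since $r$ is real, the stabilizers of $\nu$ and $\nu'$ are then $V_\hx$ and $V_{\hx'}$, and $\supp\tau$ has direction $W_\hx$. Thus $\beta W_\hx=\alpha V_\hx=V_{\hx'}$, and we take $\Pi_\hx=D\phi_\hx(0)(W_\hx\times V_\hx)$.
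\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
By Proposition~\ref{prop:alg}, it is enough to derive a contradiction from the assumption that $f$ has no local structure. Then $\lambda_1>\lambda_2$ by Proposition~\ref{prop:equal}, and all the results above apply. We are free to multiply each $\pi_\hx$ by a constant, transporting $\nu_\hx$ with it. For a typical triple of histories, we write $\pi,\pi',\pi''$ for the corresponding functions. Their differentials are pairwise independent near $x_0$.

Suppose first that $M$ is open and $V_\hx$ is a line, normalized to be $\RR$. Apply Proposition~\ref{prop:drift} to neighbours. At almost every nearby point, the differentials of $\Im\pi$, $\Im\pi'$ and $\Im\pi''$ vanish on a common real plane. They are thus linearly dependent on $J$, and hence everywhere. So in the coordinates $(\pi,\pi')$, the holomorphic partial derivatives of $\pi''$ are real, and therefore constant. The affine structure defined by $(\pi,\pi')$ is then independent of the two pasts, and it is a local structure.

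In the remaining cases we can normalize $\nu_\hx$ to be a standard Lebesgue measure near $0$. If $M$ is open, then $V_\hx=\CC$, and we take area measure on $\CC$. If $M$ is a totally real surface, then both Oseledets lines are complexifications of lines tangent to $M$. So $\pi|_M$ has rank one on $J$, and hence everywhere, and its image is an analytic arc. By~\eqref{eq:gibbs} applied to neighbours, $0\in\supp\tau_\hx$ almost surely. Thus all the nearby slices in~\eqref{eq:gibbs} have mass near $0$, and $\nu_\hx$ is carried near $0$ by that arc. By Proposition~\ref{prop:drift}, the arc is a segment of $V_\hx$, and we normalize $\nu_\hx$ to be length measure on $\RR$.

With these normalizations, $\pi_{\hx_1}\circ f$ is $\pi_\hx$ times a constant whose modulus, $\sqrt d$ or $d$, does not depend on $\hx$. Let $\ell(\hx)$ be the norm of $d\pi_\hx$ on $E(x_0)$. Then $\ell(\hx_n)/\ell(\hx'_n)$ is independent of $n$. But $\hx_n$ and $\hx'_n$ approach each other, and infinitely often both lie in a compact set on which $\ell$ is continuous. So the ratio is $1$. Passing to neighbours, we find that
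\begin{equation}\label{eq:circles}
|d\pi|=|d\pi'|=|d\pi''|\quad\text{on }E(y),\text{ for almost every }y\text{ near }x_0.
\end{equation}
If $M$ is totally real, this says that $E(y)$ is one of the two holomorphic line fields $\ker d(\pi\pm\pi')$. If $M$ is open, write $d\pi''=a\,d\pi+a'\,d\pi'$, with $aa'\neq0$. The slope $\zeta=d\pi'/d\pi$ of $E(y)$ satisfies $|\zeta|=|a+a'\zeta|=1$. These equations have at most two solutions, which are real-analytic near a suitable point of $J$.

Let $\Gamma$ be the support of the image of $\mu$ under $y\mapsto(y,E(y))$. Its fibres are invariant and have at most two points. By Lemma~\ref{lem:atoms}, almost every fibre is $\{E(y)\}$. Since $\Gamma$ is closed, $E$ agrees almost everywhere with just one of the analytic solutions near some point of $J$. By ergodicity, $E$ is analytic in this sense near almost every point. In the totally real case it is holomorphic, and we have a local structure.

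If $M$ is open, the real-analytic extension of $E$ is unique, and so is invariant. Its derivative $\bar\partial E$ is an invariant antilinear map from the tangent space to $E^*\otimes Q$, where $Q$ is the quotient of the tangent space by $E$. Suppose it is non-zero on a set of positive measure. Then its kernel is $E$, by Lemma~\ref{lem:atoms}, and it gives an invariant isomorphism $\overline Q\cong E^*\otimes Q$. Comparing Lyapunov exponents gives $\lambda_1=\lambda_1-\lambda_2$, which is false. So $\bar\partial E$ vanishes on $J$, and hence identically. Once more $E$ is a local structure.
\end{proof}

\section{Global heights}\label{sec:global}

We work over a number field $k$ over which the data are defined, and fix an embedding $\overline{k}\subseteq\CC$. A sequence of points or curves in a variety is \emph{generic} if each proper closed subvariety contains only finitely many of its terms. We use two equidistribution theorems.

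\begin{enumerate}
\item[(E1)] (Yuan~\cite[Section~3]{yuan}.) Let $D_i\subseteq\PP^2$ be a generic sequence of irreducible curves with $\hat h_f(D_i)/\deg D_i\to0$. Then the average of $T\wedge[D]/\deg D$ over the Galois conjugates $D$ of $D_i$ converges to $\mu$.
\item[(E2)] (Yuan--Zhang~\cite[Sections~5.3 and~5.4]{yz}.) Let $\overline N$ be a nef adelic line bundle on a quasi-projective variety over $k$, and suppose that the top power of its curvature is non-zero. Then the Galois orbits of a generic sequence of points with $h_{\overline N}\to0$ equidistribute to the normalization of that measure.
\end{enumerate}

The discs in~\eqref{eq:woven} will come from uniformization. Fix a continuous, compactly supported $\chi\geq0$ on $\DD$ with integral $1$ for hyperbolic area. Let $Y=\Gamma\backslash\DD$ be a hyperbolic Riemann surface of genus $g$ with $s$ punctures. The covering maps $\kappa:\DD\to Y$ form the space $\Gamma\backslash\operatorname{Aut}(\DD)$, which has a Haar measure $\theta_Y$ of mass $2\pi(2g-2+s)$. Unfolding the integral shows that every measure $\sigma$ on $Y$ satisfies
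\begin{equation}\label{eq:unfold}
\sigma=\int\kappa_*(\chi\cdot\kappa^*\sigma)\,d\theta_Y(\kappa).
\end{equation}
Let $\Lambda\subseteq\PP^2$ be the union of the six lines $X_i=0$ and $X_i=X_j$, in coordinates chosen so that $\Lambda$ contains none of the countably many curves considered below. On a disc avoiding $\Lambda$, each ratio $X_i/X_j$ omits $0$, $1$ and $\infty$. By Montel's theorem, the holomorphic maps $\DD\to\PP^2\setminus\Lambda$ have compact closure $\mathcal{K}$ among holomorphic maps $\DD\to\PP^2$.

\begin{proof}[Proof of Theorem~\ref{th:gap}]
Write $g(D)$ for the geometric genus. We claim that, for some $\epsilon>0$, the set $\Sigma$ of irreducible curves with
\[2g(D)-2\leq\deg D\qquad\text{and}\qquad\hat h_f(D)\leq\epsilon\deg D\]
is finite. If not, there is a sequence $D_i$ as in (E1) which satisfies the first inequality. For each conjugate $D$ of $D_i$, apply~\eqref{eq:unfold} to the normalization of $D\setminus\Lambda$ and to the pullback of $T$, which has no atoms. The average in (E1) then takes the form of the right-hand side of~\eqref{eq:woven}, with a measure of mass at most $14\pi$ on $\mathcal{K}$. The integrand is continuous in $\kappa$, because $T$ has continuous potentials. Taking a weak limit, we find that $\mu$ is woven. This contradicts Theorem~\ref{th:rigid}, and the claim follows.

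After decreasing $\epsilon$, every curve in $\Sigma$ has height zero. For any irreducible $D$, the Riemann--Hurwitz formula and the transformation law for heights give
\[\frac{2g(f(D))-2}{\deg f(D)}\leq\frac1d\cdot\frac{2g(D)-2}{\deg D},\qquad\frac{\hat h_f(f(D))}{\deg f(D)}=d\cdot\frac{\hat h_f(D)}{\deg D}.\]
So $f$ maps $\Sigma$ into itself, and its members are preperiodic. Now suppose that $\hat h_f(D)<\epsilon/d$, and let $n$ be least with $d^n\geq\deg D$. Since $2g(D)-2\leq(\deg D)^2$, we obtain $f^n(D)\in\Sigma$. This proves the bound with $c=\epsilon/d$. It also shows that every periodic curve lies in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rel}]
Suppose first that $\hat h_f(P)=0$. By the Northcott theorem of Gauthier and Vigny~\cite{gv}, a point of height zero for a non-isotrivial map has an iterate in a proper invariant subvariety. So $f$ is isotrivial. After a finite base change, a conjugation, and the removal of finitely many parameters, $f$ is constant. Then $P$ is constant too, and $\hat h_{f_t}(P_t)$ is a positive constant.

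Now let $\hat h_f(P)>0$, and suppose that $\hat h_{f_{t_i}}(P_{t_i})\to0$ for distinct parameters $t_i$. Removing finitely many points, we may assume that $B$ is hyperbolic. By~\cite[Section~6.1]{yz}, there is a nef adelic line bundle $\overline L$ on $B\times\PP^2$ with height $(t,x)\mapsto\hat h_{f_t}(x)$. Its curvature $\widehat T$ has continuous potentials, restricts to the Green current $T_t$ on each fibre, and satisfies $f^*\widehat T=d\widehat T$ and $\widehat T^3=0$. Let $s_n(t)=(t,f_t^n(P_t))$. The measure $\beta=s_0^*\widehat T=d^{-n}s_n^*\widehat T$ has no atoms, and its mass is $\hat h_f(P)$ by~\cite[Theorem~B]{gv}. By (E2), the Galois orbits of the $t_i$ equidistribute to $\beta/\hat h_f(P)$.

Since the orbit of $P$ is dense, the curves $s_n(B)$ are generic along a subsequence of $n$. Let $p:B\times\PP^2\to B$ be the projection, and put $\overline N=\overline L+p^*s_0^*\overline L$. The top power of its curvature is $3\widehat T^2\wedge p^*\beta$, and the $\overline N$-height of $s_n(t_i)$ is $(d^n+1)\hat h_{f_{t_i}}(P_{t_i})$. We choose $i=i(n)$ growing so quickly that these points are generic, that their heights tend to zero, and that their Galois orbits are asymptotic to $s_{n*}\beta/\hat h_f(P)$. Then (E2) gives, along the subsequence,
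\begin{equation}\label{eq:fibrewise}
s_{n*}\beta\to\widehat T^2\wedge p^*\beta=\int\delta_t\times\mu_t\,d\beta(t),
\end{equation}
where $\mu_t$ is the equilibrium measure of $f_t$.

Let $Y_n\subseteq B$ be the set where $f_t^n(P_t)\notin\Lambda$. It has fixed genus and $O(d^n)$ punctures. By~\eqref{eq:unfold},
\[s_{n*}\beta=\int\kappa_*(\chi\cdot\kappa^*\widehat T)\,d\theta_n(\kappa),\]
where $\theta_n$ is the image of $d^{-n}\theta_{Y_n}$ under composition with $s_n$. The measures $\theta_n$ have bounded mass, and they live on the space of pairs $\kappa=(\kappa_1,\kappa_2)$ with $\kappa_1:\DD\to B$ holomorphic and $\kappa_2\in\mathcal{K}$. By the Schwarz lemma, $\kappa\mapsto\kappa_1(0)$ is proper on this space. So the integrand, tested against a compactly supported function, is continuous and compactly supported. We may therefore pass to a vague limit $\theta$ of the $\theta_n$.

Apply~\eqref{eq:unfold} also to the hyperbolic area form $\alpha$ of $B$. This gives $\iint\chi\,\kappa_1^*\alpha\,d\theta_n=O(d^{-n})$, so $\kappa_1$ is a constant $t$ for $\theta$-almost every $\kappa$. With~\eqref{eq:fibrewise} we obtain
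\[\int\delta_t\times\mu_t\,d\beta(t)=\int\delta_t\times\kappa_{2*}(\chi\cdot\kappa_2^*T_t)\,d\theta(t,\kappa_2).\]
Disintegrating over $t$, we see that $\mu_t$ is woven for $\beta$-almost every $t$. As $\beta$ has no atoms, we may take such a $t$ outside $B(\Qbar)$. Then $f_t$ is the generic fibre after an extension of scalars to $\CC$, and it preserves a web by Theorem~\ref{th:rigid}. The existence of an invariant web of given degree is unaffected by extensions of algebraically closed fields. So the generic fibre preserves a web, a contradiction.
\end{proof}

\appendix

\section{Invariant webs}\label{ap:webs}

Here we prove Proposition~\ref{prop:alg}, and show that the general map preserves no web. We use three results of Briend and Duval~\cite{bd1, bd2}; see also~\cite{ds}. Repelling periodic points equidistribute to $\mu$. So do the iterated preimages of any point outside the largest proper totally invariant algebraic set $\mathcal{E}$. Finally, there is an $l$ such that the set $Z$ of critical values of $f^l$ has the following property. If $\Delta$ is a closed topological disc disjoint from $Z$, in a line not contained in the postcritical set, then for large $n$ at least $0.99d^{2n}$ inverse branches of $f^n$ are defined near $\Delta$ and map it to sets of diameter $O(d^{-n/2})$.

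\begin{lemma}\label{lem:continue}
If $f$ has a local structure, then there is an $f$-invariant structure of the same kind on $\PP^2\setminus Z$.
\end{lemma}

\begin{proof}
Choose a finite union $O$ of disjoint balls, carrying a holomorphic structure $s$ which induces the given germs almost everywhere, and an open set $O'\Subset O$ with $\mu(O')>0.99$. Take $a\in J\cap O$ outside the postcritical set and $\mathcal{E}$. Every $a'\in f^{-n}(a)\cap O$ lies in $J$, so $f^n$ carries the germ of $s$ at $a'$ to its germ at $a$.

Given $y\notin Z$, take a disc $\Delta$ as above containing $a$ and $y$. For large $n$, at least $0.97d^{2n}$ inverse branches map $\Delta$ into $O$. Each gives an analytic continuation of the germ $s_a$ along $\Delta$, so they all give the same germ at $y$. This germ is the image of $s$ at a majority of the points of $f^{-n}(y)$, for every large $n$. Hence it depends on neither $\Delta$ nor $a$. By moving $\Delta$ slightly, we see that these germs fit together. They define a structure on $\PP^2\setminus Z$ which agrees with $s$ near almost every point of $O$. Since $\mu(O\cap f^{-1}(O))>0$, it is preserved by $f$ on an open set, and so everywhere.
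\end{proof}

\begin{lemma}\label{lem:projective}
If $f$ has a local structure made of projective structures, then some iterate has one made of regular webs.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:continue}, and replace $f$ by an iterate with a repelling fixed point outside $Z$. In a suitable projective chart at this point, $f$ is a linear map $A$. The chart extends to a map $\phi:\CC^2\to\PP^2$ with discrete fibres and $f\circ\phi=\phi\circ A$. It pulls our structure back to the standard one.

If $\phi$ takes the same value at two unramified points, the germ $\psi$ between them with $\phi\circ\psi=\phi$ is therefore projective. It is even affine. Otherwise this identity would extend $\phi$ to the complement of a point in $\PP^2$, making it rational, and $f\circ\phi=\phi\circ A$ would be impossible by degrees. Let $\Gamma$ be the group of affine maps $\psi$ with $\phi\circ\psi=\phi$. Then $A\Gamma A^{-1}\subseteq\Gamma$, and $\Gamma$ has finite stabilizers.

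Let $G$ be the group of linear parts of $\bigcup_nA^{-n}\Gamma A^n$. It is normalized by $A$. Each of its elements has finite order or has the eigenvalue $1$, since an affine map without that eigenvalue has a fixed point. So $G$ has no non-abelian free subgroup: the commutator subgroup of one would consist of unipotent matrices. By the Tits alternative, $G$ is virtually solvable. Hence the group generated by $G$ and $A$ is not Zariski dense in $\operatorname{PGL}_2$, and it preserves a finite set of directions. The corresponding constant web descends to an invariant regular web on the image of the unramified locus of $\phi$. This open set has full measure, as it contains every point outside the postcritical set and $\mathcal{E}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
If $f^k$ preserves a web, then $f$ preserves the superposition of its first $k$ pullbacks. So we may replace $f$ by an iterate, and by the two lemmas we have an invariant regular web on $\PP^2\setminus Z$. Its coefficients, as a symmetric differential up to scale, define a meromorphic map $\Theta$ to a projective space. Invariance means that $\Theta\circ f=H\Theta$, where $H$ is a matrix of homogeneous forms of one degree with $\det H\neq0$.

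Every point outside $\mathcal{E}$ has an iterated preimage outside $Z$, near which the iterate is a finite branched covering. So $\Theta$ extends meromorphically to $\PP^2\setminus\mathcal{E}$, and then across the isolated points of $\mathcal{E}$ by Levi's theorem. If $\mathcal{E}$ contains no curve, then $\Theta$ is rational.

Otherwise, let $\Psi=0$ be the curve in $\mathcal{E}$, and let $\Omega$ be its complement. After iterating and scaling, $\Psi\circ F=\Psi^d$ for a homogeneous lift $F$ of $f$. In the canonical metric, $\rho=-\log\|\Psi\|$ is then a continuous exhaustion of $\Omega$ with $\rho\circ f=d\rho$. Writing $\omega$ for both Fubini--Study forms, we have
\begin{equation}\label{eq:area}
\int_{\rho\leq d^n}\Theta^*\omega\wedge\omega=\int_{\rho\leq1}d^{-n}(\Theta\circ f^n)^*\omega\wedge d^{-n}f^{n*}\omega.
\end{equation}
Put $H_n=(H\circ F^{n-1})\cdots H$ and $u_n=d^{-n}\log(\|H_n\Theta\|/\|\Theta\|)$, again in the canonical metric. Up to $O(nd^{-n})$, the function $u_n$ lies between $d^{-n}\sum_{j<n}\log\|\det H\|\circ f^j$ and $0$. These lower bounds are $cT$-plurisubharmonic for a fixed $c$, and have bounded $\mu$-integrals. So $u_n$ is bounded in $L^1$. Enlarging $c$, we also have
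\[d^{-n}(\Theta\circ f^n)^*\omega\leq dd^cu_n+cT+\Theta^*\omega,\]
so the currents on the left have locally bounded mass in $\Omega$. By the Chern--Levine--Nirenberg inequality, \eqref{eq:area} is bounded. Thus $\Theta$ has finite area on almost every line. It is therefore rational on almost every line, and so it is rational.
\end{proof}

\begin{proposition}\label{prop:general}
Let $\mathcal{U}$ be the set of endomorphisms $f$ of $\PP^2$ of degree $d\geq2$ such that, for some $n$, every fibre of $f^n$ contains more than $3d^{n+2}$ unramified points. Then $\mathcal{U}$ is Zariski open and non-empty, and no member of $\mathcal{U}$ preserves a web.
\end{proposition}

In particular, the hypothesis on $f$ in Theorem~\ref{th:rel} holds as soon as one $f_t$ lies in $\mathcal{U}$.

\begin{proof}
The number $u_n(y)$ of unramified points in $f^{-n}(y)$ is lower semicontinuous in $(f,y)$, so $\mathcal{U}$ is open. By B\'{e}zout's theorem, a curve of degree $e$ contains at most $ed^n$ points of $f^{-n}(y)$. The critical values of $f$ form a curve of degree at most $3d(d-1)$. It follows that $d^{-2n}u_n(y)-3d^{2-n}$ is non-decreasing in $n$. The set $X$ where its limit is zero is therefore Zariski closed, and $f\in\mathcal{U}$ exactly when $X$ is empty.

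If $X$ is empty, every point has unramified iterated preimages off any given curve. An invariant web is then regular everywhere. As $\PP^2$ is simply connected, it splits into non-singular foliations, and there are none on $\PP^2$.

It remains to find a member of $\mathcal{U}$. The condition that $u_1>0$ everywhere is Zariski open. For $d\geq3$ it holds for the symmetric square of a general rational function. For $d=2$ it holds for a net of conics containing no double line, since a pencil of conics with finite base scheme and no reduced base point contains a double line. Under this condition $X\subseteq f(X)$, so if $X$ is non-empty it has a periodic component, and hence contains a periodic point. That point is postcritical. But the locus of points of exact period $m$ for the generic map is irreducible, by Fakhruddin~\cite{fak}, and the power map has a point of each period which is not postcritical. So the very general map has no postcritical periodic point, and it lies in $\mathcal{U}$.
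\end{proof}

\begin{thebibliography}{99}
\bibitem{ad} F.~Amoroso and S.~David, Minoration de la hauteur normalis\'{e}e dans un tore, \emph{J. Inst. Math. Jussieu} 2 (2003).
\bibitem{av} A.~Avila and M.~Viana, Extremal Lyapunov exponents: an invariance principle and applications, \emph{Invent. Math.} 181 (2010).
\bibitem{bdem} M.~Baker and L.~DeMarco, Preperiodic points and unlikely intersections, \emph{Duke Math. J.} 159 (2011).
\bibitem{bq} Y.~Benoist and J.-F.~Quint, Mesures stationnaires et ferm\'{e}s invariants des espaces homog\`{e}nes, \emph{Ann. of Math.} 174 (2011).
\bibitem{bdm} F.~Berteloot, C.~Dupont and L.~Molino, Normalization of bundle holomorphic contractions and applications to dynamics, \emph{Ann. Inst. Fourier} 58 (2008).
\bibitem{bd1} J.-Y.~Briend and J.~Duval, Exposants de Liapounoff et distribution des points p\'{e}riodiques d'un endomorphisme de $\CC\PP^k$, \emph{Acta Math.} 182 (1999).
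\bibitem{bd2} J.-Y.~Briend and J.~Duval, Deux caract\'{e}risations de la mesure d'\'{e}quilibre d'un endomorphisme de $\PP^k(\CC)$, \emph{Publ. Math. IH\'{E}S} 93 (2001).
\bibitem{brh} A.~Brown and F.~Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017).
\bibitem{cs} G.~S.~Call and J.~H.~Silverman, Canonical heights on varieties with morphisms, \emph{Compositio Math.} 89 (1993).
\bibitem{cm} S.~S.~Chern and J.~K.~Moser, Real hypersurfaces in complex manifolds, \emph{Acta Math.} 133 (1974).
\bibitem{dm} L.~DeMarco and N.~M.~Mavraki, The geometry of preperiodic points in families of maps on $\PP^N$, preprint (2024).
\bibitem{dinh} T.-C.~Dinh, Suites d'applications m\'{e}romorphes multivalu\'{e}es et courants laminaires, \emph{J. Geom. Anal.} 15 (2005).
\bibitem{ds} T.-C.~Dinh and N.~Sibony, Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings, in \emph{Holomorphic dynamical systems}, Lecture Notes in Math. 1998, Springer, 2010.
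\bibitem{duj} R.~Dujardin, Laminar currents in $\PP^2$, \emph{Math. Ann.} 325 (2003).
\bibitem{dfr} R.~Dujardin, C.~Favre and M.~Ruggiero, On the dynamical Manin--Mumford conjecture for plane polynomial maps, preprint (2023).
\bibitem{dupont} C.~Dupont, On the dimension of invariant measures of endomorphisms of $\CC\PP^k$, \emph{Math. Ann.} 349 (2011).
\bibitem{fak} N.~Fakhruddin, The algebraic dynamics of generic endomorphisms of $\PP^n$, \emph{Algebra Number Theory} 8 (2014).
\bibitem{fg} C.~Favre and T.~Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Princeton University Press, 2022.
\bibitem{fp1} C.~Favre and J.~V.~Pereira, Foliations invariant by rational maps, \emph{Math. Z.} 268 (2011).
\bibitem{fp2} C.~Favre and J.~V.~Pereira, Webs invariant by rational maps on surfaces, \emph{Rend. Circ. Mat. Palermo} 64 (2015).
\bibitem{gh} Z.~Gao and P.~Habegger, The relative Manin--Mumford conjecture, preprint (2023).
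\bibitem{gt} T.~Gauthier and J.~Taflin, Sparsity and uniformity in dynamical Manin--Mumford problems, arXiv:2610.15169.
\bibitem{gtv} T.~Gauthier, J.~Taflin and G.~Vigny, Sparsity of postcritically finite maps of $\PP^k$ and beyond: a complex analytic approach, \emph{Publ. Math. IH\'{E}S} 143 (2026).
\bibitem{gv} T.~Gauthier and G.~Vigny, The geometric dynamical Northcott and Bogomolov properties, arXiv:1912.07907.
\bibitem{gny} D.~Ghioca, K.~D.~Nguyen and H.~Ye, The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{ingram} P.~Ingram, Explicit canonical heights for divisors relative to endomorphisms of $\PP^N$, preprint (2022).
\bibitem{dao} Z.~Ji and J.~Xie, DAO for curves, arXiv:2302.02583.
\bibitem{jx} Z.~Ji and J.~Xie, Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation, arXiv:2607.12561.
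\bibitem{jy} Z.~Ji and J.~W.~Yap, Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\PP^1)^n$, arXiv:2610.40152.
\bibitem{kuhne} L.~K\"{u}hne, The relative Bogomolov conjecture for fibered products of elliptic curves, \emph{J. Reine Angew. Math.} 795 (2023).
\bibitem{led} F.~Ledrappier, Positivity of the exponent for stationary sequences of matrices, in \emph{Lyapunov exponents (Bremen, 1984)}, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{mz} D.~Masser and U.~Zannier, Torsion points on families of simple abelian surfaces and Pell's equation over polynomial rings, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{ms} N.~M.~Mavraki and H.~Schmidt, On the dynamical Bogomolov conjecture for families of split rational maps, \emph{Duke Math. J.} 174 (2025).
\bibitem{yuan} X.~Yuan, Big line bundles over arithmetic varieties, \emph{Invent. Math.} 173 (2008).
\bibitem{yz} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.
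\bibitem{zhang} S.-W.~Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} 4 (1995).
\end{thebibliography}

\end{document}
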